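\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{{\cal K}}
\newcommand{\LL}{{\cal L}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\begin{center}
{\LARGE Large transcendence degree for values\\[4pt] of Ramanujan's functions.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{15pt}

\noindent{\footnotesize {\bf Abstract.} Let $q_1,\ldots,q_n$ be pairwise multiplicatively independent algebraic numbers in the complex or $p$-adic unit disc which generate a group of rank two. We prove that at least $n$ of the $3n$ numbers $E_2(q_i),E_4(q_i),E_6(q_i)$ are algebraically independent. The $q_i$ may also be transcendental, if their Tate curves are pairwise non-isogenous. An infinite set of such points in a group of any finite rank gives infinite transcendence degree.}

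\section{Introduction.}

Write $\KK$ for $\CC$ or $\CC_p$. Ramanujan's functions
\[E_2=1-24\sum_{k\geq1}\frac{kq^k}{1-q^k},\quad E_4=1+240\sum_{k\geq1}\frac{k^3q^k}{1-q^k},\quad E_6=1-504\sum_{k\geq1}\frac{k^5q^k}{1-q^k}\]
are analytic in the open unit disc of $\KK$. The basic result on their values concerns one point at a time (\cite{Ne}, and \cite{NP}, chapters 3 and 4).

\begin{Theorem}[Nesterenko]\label{th:nest}
If $q\in\KK$ and $0<|q|<1$, at least three of $q,E_2(q),E_4(q),E_6(q)$ are algebraically independent.
\end{Theorem}

The functional part of the proof has been carried over to other settings. Pellarin \cite{Pe} extended the multiplicity estimate to cocompact triangle groups. Bertrand and Zudilin \cite{BZ}, Pellarin, and Fonseca studied the differential rings of Siegel and Hilbert modular forms (see the survey \cite{Fo}). The arithmetic question behind this work is how to obtain more than three independent values. For pairwise multiplicatively independent algebraic $q_1,\ldots,q_n$, Andr\'e's generalized period conjecture (\cite{An}, chapter 23) predicts that all $3n$ values of $E_2,E_4,E_6$ are independent. To our knowledge, no lower bound larger than $3$ was known at algebraic points, however many are used. We prove one that grows linearly with $n$.

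Call a set of elements $q\in\KK$ with $0<|q|<1$ {\em admissible} if
\begin{itemize}
\item any two of them are multiplicatively independent, and
\item when $\KK=\CC$, no two of them are of the form $e^{2\pi{\rm i}\tau},e^{2\pi{\rm i}\gamma(\tau)}$ with $\tau$ algebraic and $\gamma\in{\bf GL}_2^+(\QQ)$.
\end{itemize}
Both conditions hold if the Tate curves $\KK^\times/q^\ZZ$ are pairwise non-isogenous. For algebraic $q$ the second is automatic, by the Gelfond--Schneider theorem.

\begin{Theorem}\label{th:two}
Let $n\geq3$, and let $\{q_1,\ldots,q_n\}$ be an admissible set of $n$ elements which generates a multiplicative group of rank $2$. Then
\begin{eqnarray}
\trdeg\QQ\big(E_2(q_i),E_4(q_i),E_6(q_i):1\leq i\leq n\big)&\geq&n,\label{eq:main1}\\
\trdeg\QQ\big(E_4(q_i),E_6(q_i):1\leq i\leq n\big)&\geq&\lfloor n/2\rfloor.\label{eq:main2}
\end{eqnarray}
\end{Theorem}

\begin{Theorem}\label{th:rank}
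Let ${\cal Q}$ be an infinite admissible set contained in a subgroup of $\KK^\times$ of finite rank. Then $\QQ(E_4(q),E_6(q):q\in{\cal Q})$ has infinite transcendence degree.
\end{Theorem}

Theorem \ref{th:two} applies for instance to $q_i=2^{-1}3^{-i}$ in $\CC$, and to $q_i=2\cdot3^i$ in $\CC_3$. It also says something about the values of a single series.

\begin{Corollary}\label{cor}
There is $c>0$ such that, for all large $M$, at least $c(\log M)^2$ of the real numbers $\sum_{k\geq0}b^{-k^2}$, $b=2,\ldots,M$, are algebraically independent. The same holds for the numbers $\prod_{k\geq1}(1-b^{-k})$.
\end{Corollary}

These results are modular counterparts of the large transcendence degree theorems of Chudnovsky, Philippon and Diaz for the exponential function \cite{Ch,Ph1,Di}. Unlike those theorems, they need no hypothesis of Diophantine approximation.

In December 2026, OpenAI announced proofs of Schanuel's conjecture and of a period theorem for varieties over $\overline\QQ$ \cite{OA}; we rely on the descriptions in \cite{Fe,Xi}. Those statements bear on our numbers when $\KK=\CC$ and the invariants $j(q_i)$ are algebraic, whereas $j(q)$ is transcendental for every algebraic $q$ \cite{BDGP}. We do not use them. We do not reach the conjectural value $3n$, and our method needs a cusp, so it does not apply to the cocompact groups of \cite{Pe}.

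\subsection{Outline of the paper and of the proofs.}

Nesterenko's auxiliary function lives on the $q$-disc, and its direct analogue on a polydisc gains nothing in the exponents. We work instead on the product $A$ of the $n$ Tate curves. In rank two there is a subtorus of $(\KK^\times)^n$, of dimension $m$ close to $n/2$, which contains a group of periods of rank $m-1$. On this subtorus a theta function of $A$ has as few independent Fourier coefficients as a function of one variable. Nevertheless its jets of order $S$ provide about $S^m$ conditions.

In section \ref{s:theta} we deduce that a certain matrix of polynomials in the $3n$ values is very close to a matrix of small rank (proposition \ref{p:rank}). The periodicity used there is the one behind the theta decomposition of Jacobi forms (\cite{EZ}, \S5). In section \ref{s:zero} we show that the matrix has full rank near our point, unless there are isogenies of small degree (proposition \ref{p:zero}), and we control these isogenies. Section \ref{s:end} combines the two facts with Philippon's criterion.

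\section{Theta series.}\label{s:theta}

Fix $q_1,\ldots,q_n\in\KK$ with $0<|q_i|<1$. Let $\Gamma$ be the group they generate, and let $a_i$ be the image of $q_i$ in $\Gamma\otimes\QQ\cong\QQ^r$. For $s\geq0$ put
\[C_s=\{(F(a_1),\ldots,F(a_n)):F\mbox{ a form of degree }s\mbox{ over }\QQ\}\subset\QQ^n.\]
Fix $s$. Taking orthogonals for the standard dot product, set
\[W=C_{s+1},\quad U=C_s^\perp,\quad e=\dim C_s,\quad m=\dim W,\quad g=n-e,\quad t=m-e.\]
We assume $t\geq1$. Choose bases $u_1,\ldots,u_g$ of $U$ and $w_1,\ldots,w_m$ of $W$ in $\ZZ^n$. For multi-indices $\alpha\in\NN^g$ and $\beta\in\NN^m$, let $\partial_u^\alpha$ and $\partial_w^\beta$ be the corresponding products of directional derivatives in variables $z_1,\ldots,z_n$. Implied constants, and the positive constants $c_1,c_2,\ldots$, depend only on fixed data. The {\em height} of a polynomial over $\ZZ$ is the logarithm of the largest absolute value of its coefficients.

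Let $P,Q,R$ be indeterminates. Let $\sigma,\wp$ be the Weierstrass functions with $g_2=Q/12$ and $g_3=-R/216$, and put
\[\varphi_0=e^{Pz^2/12}\sigma(z)^2,\qquad\varphi_1=\varphi_0\wp=e^{Pz^2/12}(\sigma'^2-\sigma\sigma'').\]
Take integers $S\geq2$, $1\leq\ell\leq S$ and $0\leq D\leq S$. For $h\in\{0,\ldots,\ell\}^n$ put
\[f_h(z)=\prod_{i=1}^n(\varphi_0^{\ell-h_i}\varphi_1^{h_i})(z_i;P_i,Q_i,R_i).\]
We study the matrix $M$ with entries
\[M_{\mu\beta}=6^{2S}\,(\partial_u^\alpha\partial_w^\beta f_h)(0).\]
Its rows are indexed by $\mu=(h,\alpha)$ with $|\alpha|\leq D$, and its columns by $\beta$ with $|\beta|\leq S$. The number of rows is $N=(\ell+1)^n\binom{D+g}{g}$.

\subsection{Arithmetic properties.}

\begin{Lemma}\label{l:height}
The entries of $M$ are polynomials over $\ZZ$ in the $3n$ variables $P_i,Q_i,R_i$, of degree at most $S$ and height $O(S\log S)$.
\end{Lemma}
\pf By Weierstrass's expansion, the derivatives of $\sigma$ at $0$ lie in $\ZZ[g_2/2,2g_3]$. By the Leibniz rule, a derivative of $f_h$ of order $k\leq2S$ at $0$ is therefore a polynomial over $\ZZ$ in the $P_i/6$, $Q_i/24$, $R_i/108$. Give these the weights $2,4,6$, and give $z$ the weight $-1$. Then $\varphi_0,\varphi_1$ have weights $-2,0$, so the derivative has weight at most $k$. Thus its degree is at most $k/2$ and its denominator divides $6^k$. Finally $\varphi_0,\varphi_1$ are entire in $(z,P,Q,R)$, and Cauchy's inequality on the unit polydisc bounds the coefficients by $c_1^{\ell+k}k!$.

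\subsection{Analytic properties.}

Let $\omega=(E_2(q_i),E_4(q_i),E_6(q_i))_{i\leq n}\in\KK^{3n}$. Let $\omega^0$ be the point obtained from $\omega$ by replacing every $E_2(q_i)$ by $0$.

\begin{Proposition}\label{p:rank}
Let $\xi=\omega$, or let $D=0$ and $\xi=\omega^0$. Suppose that $S$ is large and $V\geq S(\log S)^2$. There are a set $J$ of $O(\ell^e(\ell V)^{t/2})$ column indices and elements $\lambda_{\beta\gamma}\in\KK$ with $|\lambda_{\beta\gamma}|\leq1$ such that
\[\Big|M_{\mu\beta}(\xi)-\sum_{\gamma\in J}\lambda_{\beta\gamma}M_{\mu\gamma}(\xi)\Big|\leq\exp(-V)\quad\mbox{for all }\mu,\beta.\]
\end{Proposition}
\pf For $(P,Q,R)=(E_2,E_4,E_6)(q)$ and $x=e^z$, the classical expansions are
\begin{eqnarray*}
\varphi_0&=&(x-2+x^{-1})\prod_{k\geq1}\frac{(1-q^kx)^2(1-q^kx^{-1})^2}{(1-q^k)^4},\\
\wp&=&\frac1{12}+\sum_{k\in\ZZ}\frac{q^kx}{(1-q^kx)^2}-2\sum_{k\geq1}\frac{q^k}{(1-q^k)^2}.
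\end{eqnarray*}
Both $\varphi_0$ and $12\varphi_1$ belong to $\ZZ[x,x^{-1}][[q]]$, and both satisfy $\varphi(qx)=q^{-1}x^{-2}\varphi(x)$. These are formal identities in $q$, so they hold over $\KK$.

At $\omega$ we thus have $f_h=\sum_{\nu\in\ZZ^n}f_{h,\nu}x^\nu$, where
\begin{equation}\label{eq:rec}
f_{h,\nu+2\ell y}=f_{h,\nu}\prod_iq_i^{\ell y_i^2+y_i\nu_i}\qquad(y\in\ZZ^n).
\end{equation}
Cauchy's inequality gives $|f_{h,\nu}|\leq c_2^\ell$. By (\ref{eq:rec}), the quantity $|f_{h,\nu}|\prod_i|q_i|^{-\nu_i^2/4\ell}$ depends only on $\nu$ modulo $2\ell$. Hence
\begin{equation}\label{eq:gauss}
|f_{h,\nu}|\leq c_3^\ell\exp(-c_4\|\nu\|^2/\ell).
\end{equation}
Write $u(\nu)=(u_j\cdot\nu)_j\in\ZZ^g$ and $w(\nu)=(w_j\cdot\nu)_j\in\ZZ^m$. For $\chi\in\ZZ^m$, let $G_\chi\in\KK^N$ be the vector whose coordinate of index $(h,\alpha)$ is
\[\sum_{w(\nu)=\chi}f_{h,\nu}\,u(\nu)^\alpha.\]
The column of $M(\omega)$ of index $\beta$ is then
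\begin{equation}\label{eq:col}
M_\beta(\omega)=6^{2S}\sum_{\chi\in\ZZ^m}\chi^\beta G_\chi.
\end{equation}

We show that many of the $G_\chi$ are proportional. Let $y\in C_s\cap\ZZ^n$ and $\nu\in W^\perp\cap\ZZ^n$. Coordinatewise multiplication by $y$ sends $C_1$ into $W$, so $\sum_iy_i\nu_ia_i=0$. This says that $\prod_iq_i^{y_i\nu_i}$ is a torsion element of $\Gamma$. Let $\Lambda$ be the lattice $C_s\cap\ZZ^n$ multiplied by the order of the torsion subgroup of $\Gamma$. For $y\in\Lambda$, the product in (\ref{eq:rec}) depends on $\nu$ only through $w(\nu)$. Moreover $u(y)=0$. Therefore
\begin{equation}\label{eq:prop}
G_{\chi+2\ell w(y)}\in\KK^\times G_\chi\qquad(y\in\Lambda).
\end{equation}
The map $w$ is injective on $\Lambda$. Indeed $(y_i\log|q_i|)_i$ lies in $W\otimes\RR$, and its dot product with $y$ is negative if $y\neq0$. So $w(\Lambda)$ has rank $e$ in $\ZZ^m$. Take a basis of $\ZZ^m$ adapted to this sublattice. By (\ref{eq:rec}), for $K\geq1$ the $G_\chi$ with $\|\chi\|\leq K$ span a space ${\cal E}$ of dimension $O(\ell^eK^t)$.

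Choose $K=c_5(\ell V)^{1/2}$ with $c_5$ large. By (\ref{eq:gauss}), the terms of (\ref{eq:col}) with $\|\chi\|>K$ contribute to each coordinate at most
\[c_3^\ell\sum_{\|\nu\|\geq K/c_6}(c_6\|\nu\|)^{2S}\exp(-c_4\|\nu\|^2/\ell)\leq\exp(-3V),\]
since $V\geq S(\log S)^2$. Every column of $M(\omega)$ is thus within $\exp(-3V)$ of ${\cal E}$.

Passing from $\omega$ to $\omega^0$ multiplies all the $f_h$ by the same function $\exp(-\ell\sum_iE_2(q_i)z_i^2/12)$. If $D=0$, the Leibniz rule makes each column of $M(\omega^0)$ a combination of those of $M(\omega)$, with coefficients of absolute value at most $\exp(O(S\log S))$. In both cases, $M_\beta(\xi)$ is within $\exp(-2V)$ of some $M'_\beta\in{\cal E}$.

Among the $M'_\beta$, choose a basis $(M'_\gamma)_{\gamma\in J}$ of their span whose determinant has the largest absolute value. By Cramer's rule, $M'_\beta=\sum_{\gamma\in J}\lambda_{\beta\gamma}M'_\gamma$ with $|\lambda_{\beta\gamma}|\leq1$. Since $|J|\leq\dim{\cal E}$ and $|J|\leq(S+1)^m$, the proposition follows.

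\section{Obstructing subgroups.}\label{s:zero}

Now let $\xi=(P_i,Q_i,R_i)_i$ be any point of $\KK^{3n}$ with $Q_i^3\neq R_i^2$ for all $i$. Let $A_i$ be the elliptic curve
\begin{equation}\label{eq:curve}
y^2=4x^3-(Q_i/12)x+R_i/216.
\end{equation}
Let $A=\prod A_i$, with its product principal polarization $L$. The forms $dx/y$ identify the tangent space of $A$ with $\KK^n$, and we view $U,W$ as subspaces of it. For an abelian subvariety $B$, let $T_B$ be its tangent space, $B'$ its complement with respect to $L$, and $\deg B=L^{\dim B}\cdot B$. Put
\[w_B=m-\dim(W\cap T_B),\qquad u_B=\dim(U\cap T_{B'}).\]

\begin{Proposition}\label{p:zero}
If the rows of $M(\xi)$ are linearly dependent, there is an abelian subvariety $B\subset A$ of codimension $k\geq1$ such that
\[S^{w_B}\deg B\leq c_7\,\ell^k(D+1)^{u_B},\]
where $c_7$ depends only on $n$.
\end{Proposition}

The proof is that of Philippon's zero estimate \cite{Ph2}. We need to keep the degrees $\ell$ and $D$ separate on a group which is not a product. So we work with line bundles, as Nakamaye does in \cite{Na}, and give the details.

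\subsection{A B\'ezout inequality.}

The following lemma is standard.

\begin{Lemma}\label{l:bezout}
Let $\LL$ be a nef line bundle on a smooth projective variety of dimension $b$. Let ${\cal J}\neq0$ be the ideal sheaf defined by some global sections of $\LL$, and let $Z$ be an irreducible component of its zero set. Then
\[{\rm length}({\cal O}_Z/{\cal J}{\cal O}_Z)\;(\LL^{\dim Z}\cdot Z)\leq\LL^b,\]
where ${\cal O}_Z$ is the local ring of the variety at the generic point of $Z$.
\end{Lemma}
\pf Blow up ${\cal J}$, and let $E$ be the exceptional divisor. Then ${\cal M}=\LL-E$ is generated by its global sections, so
\[\LL^b\geq\LL^b-{\cal M}^b=\sum_{i<b}E\cdot\LL^i\cdot{\cal M}^{b-1-i}.\]
Every component of $E$ contributes non-negatively to every term. For $i=\dim Z$, the components with image $Z$ contribute $\LL^{\dim Z}\cdot Z$ times the Hilbert--Samuel multiplicity of ${\cal J}{\cal O}_Z$ (\cite{Fu}, \S4.3). This multiplicity is at least the length, because ${\cal O}_Z$ is regular.

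\subsection{Proof of proposition \ref{p:zero}.}

The statement is algebraic, and the fields $\CC_p$ and $\CC$ are isomorphic, so we may suppose $\KK=\CC$. Write $A=\CC^n/\Omega$ with $\Omega=\prod\Omega_i$. For $\lambda\in\Omega$ we have
\begin{equation}\label{eq:aut}
f_h(z+\lambda)=f_h(z)\exp\big(2\ell\,\eta(\lambda)\cdot(z+\lambda/2)\big).
\end{equation}
By Legendre's relation, the $i$-th coordinate of $\eta(\lambda)$ is a constant multiple of $\lambda_i$ plus $\pi\overline{\lambda_i}/{\rm vol}(\Omega_i)$. Let
\[G=(\CC^n\times U^*)\big/\{(\lambda,\eta(\lambda)|_U):\lambda\in\Omega\}.\]
This is a quotient of the universal vector extension of $A$. It is an algebraic group of dimension $b=n+g$, an extension of $A$ by $U^*$.

Its standard compactification $\overline G$ \cite{Se} is a $\PP^g$-bundle over $A$, and comes from an extension of trivial vector bundles. So the divisor at infinity $H_\infty$ is nef, and $H_\infty^{g+1}=0$. The class $\LL=(D+1)H_\infty+4\ell L$ is therefore nef, and
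\begin{equation}\label{eq:vol}
\LL^b=\frac{b!}{g!}(D+1)^g(4\ell)^n.
\end{equation}

Let $(p_{h,\alpha})\neq0$ be a relation between the rows of $M(\xi)$. For $(z,v)\in\CC^n\times U^*$ put
\[F(z,v)=\sum_{h,\alpha}p_{h,\alpha}\prod_{j=1}^g\big(\partial_{u_j}-2\ell\,v(u_j)\big)^{\alpha_j}f_h(z).\]
The $f_h$ are linearly independent, so the terms of highest degree in $v$ show that $F\neq0$. Translation by $(\lambda,\eta(\lambda)|_U)$ multiplies $F$ by the factor in (\ref{eq:aut}). Hence $F$ is a section of $(D+1)H_\infty+2\ell L$. By hypothesis, $\partial_w^\beta F(0,0)=0$ for $|\beta|\leq S$.

Put $T=\lfloor S/b\rfloor$. Let $Z_j\subset G$ be the set of common zeros of the $\partial_w^\beta F$ with $|\beta|\leq jT$. Then $G\neq Z_0\supset\cdots\supset Z_b\ni0$. So for some $j<b$, a component $Y$ of $Z_j$ of maximal dimension is contained in $Z_{j+1}$. Let $H\neq G$ be the identity component of the stabilizer of $Y$. The set
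\[Z=\{x\in G:x+Y\subset Z_j\}\]
is a finite union of cosets of $H$, and it contains $H$.

View the $f_h$ as functions on $\CC^n\times U^*$. For fixed $y$, the function $x\mapsto F(x+y)f_h(x-y)$ is a section of $\LL$, by (\ref{eq:aut}). The same is true of its derivatives in $y$. Let ${\cal J}$ be defined by these derivatives, taken along $W$, of order at most $jT$, for all $h$ and all $y$ above $Y$.

The $f_h$ have no common zero. So by the Leibniz rule, ${\cal J}$ is generated locally on $G$ by the $\partial_w^\beta F(x+y)$ with $|\beta|\leq jT$ and $y$ above $Y$. Its zero set in $G$ is thus $Z$. Since $H+Y\subset Z_{j+1}$, the derivatives of order at most $T$ along $W$ of its elements vanish on $H$. By \cite{Ph2}, proposition 4.7, the length of ${\cal J}$ along $H$ is then at least $\binom{T+w}{w}$, where $w$ is the codimension of $W\cap{\rm Lie}\,H$ in $W$.

Let $B$ be the image of $H$ in $A$, let $k$ be its codimension, and let $H_0=H\cap U^*$, a vector subspace of $U^*$. Then $w\geq w_B$, and
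\[\LL^{\dim H}\cdot\overline H\geq(D+1)^{\dim H_0}(4\ell)^{n-k}\deg B.\]
Lemma \ref{l:bezout} and (\ref{eq:vol}) now give $S^{w_B}\deg B\leq c_7\ell^k(D+1)^{g-\dim H_0}$.

It remains to show that $g-\dim H_0\leq u_B$. Let $u\in U$ be annihilated by $H_0$. Then $(z,v)\mapsto v(u)$, restricted to ${\rm Lie}\,H$, factors through a $\CC$-linear form $\psi$ on $T_B$. For $\lambda\in\Omega\cap T_B$ choose $(\lambda,v)\in{\rm Lie}\,H$. Its image in $G$ is $v-\eta(\lambda)|_U$, which lies in $H_0$. So $\eta(\lambda)\cdot u=\psi(\lambda)$. Taking antilinear parts, we find
\[\sum_i\overline{z_i}\,u^{(i)}/{\rm vol}(\Omega_i)=0\qquad(z\in T_B),\]
where the $u^{(i)}$ are the coordinates of $u$. This means that $u\in T_{B'}$, as required. In particular $B=A$ would force $H=G$, so $k\geq1$. The proposition is proved.

\subsection{Abelian subvarieties of small degree.}

Call a subspace of $\QQ^n$ of dimension $j$ {\em general} if any $j$ coordinates are linearly independent on it. The orthogonal of a general subspace is general. For $1\leq k\leq n$ put
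\[{\sf w}(k)=\begin{cases}\min(k,m)&k\neq m,\\ m-1&k=m,\end{cases}\qquad
{\sf u}(k)=\begin{cases}\max(0,k-e)&k\neq e,\\ 1&k=e.\end{cases}\]

\begin{Lemma}\label{l:sub}
Let $B\subset A$ have codimension $k\geq1$. Suppose that at most one pair of the curves $A_i$ is related by an isogeny of degree at most $(\deg B)^2$. If $W$ is general, then $w_B\geq{\sf w}(k)$. If $U$ is general, then $u_B\leq{\sf u}(k)$.
\end{Lemma}
\pf Again suppose $\KK=\CC$. Let $\Pi$ be the projection onto $T_B$ along $T_{B'}$; it is orthogonal for the Riemann form of $L$. If $\epsilon\leq\deg B$ is the exponent of $L|_B$, then $\epsilon\Pi\in{\rm End}(A)$ (\cite{BL}, \S5.3). Its norm is at most $\epsilon$, so its non-zero entries are isogenies of degree at most $\epsilon^2$. Hence $\Pi$ is diagonal, apart from at most one $2\times2$ block.

Let $T_0$ be $T_B$ or $T_{B'}$, and let $j$ be its dimension. Then $T_0$ is a coordinate subspace, or it lies between coordinate subspaces of dimensions $j-1$ and $j+1$. So it meets a general subspace of dimension $j'$ in dimension $\max(0,j+j'-n)$ if $j+j'\neq n$, and in dimension at most $1$ if $j+j'=n$. Apply this with $(j,j')=(n-k,m)$ and $(j,j')=(k,n-e)$.

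\subsection{Approximate isogenies.}

We shall use proposition \ref{p:zero} at all points near $\omega$. We must therefore control isogenies between curves close to the given ones. For a large integer $X$, say that $q_i$ and $q_j$ ($i\neq j$) are {\em $X$-linked} if the curves (\ref{eq:curve}) admit an isogeny $A_i\rightarrow A_j$ of degree at most $\exp(\sqrt X)$ for some $(Q_i,R_i,Q_j,R_j)$ within $\exp(-X)$ of $(E_4(q_i),E_6(q_i),E_4(q_j),E_6(q_j))$.

\begin{Lemma}\label{l:link}
Let $\{q_1,\ldots,q_n\}$ be admissible and generate a group of rank $r\geq2$. Suppose that any $r$ of the $q_i$ are multiplicatively independent. Then for infinitely many $X$ both of the following hold.
\begin{enumerate}
\item No $q_i$ is $X$-linked to $2r-1$ of the others.
\item If $r=2$, at most one pair is $X$-linked.
\end{enumerate}
\end{Lemma}
\pf {\bf (1)} Let $\KK=\CC_p$, and suppose that $q_i,q_j$ are $X$-linked with $X$ large. The curves $A_i,A_j$ have Tate parameters $\tilde q_i,\tilde q_j$ within $O(\exp(-X))$ of $q_i,q_j$. By Tate's description of isogenies \cite{Ta}, $\tilde q_i^{\,a}=\tilde q_j^{\,b}$ for some positive integers $a,b\leq\exp(\sqrt X)$. So $|q_i^aq_j^{-b}-1|\ll\exp(-X)$.

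Comparing valuations gives $(a,b)=k(a_0,b_0)$, with $(a_0,b_0)$ independent of $X$. The unit $\varepsilon=q_i^{a_0}q_j^{-b_0}$ is not a root of unity, so $\log_p\varepsilon\neq0$. Then $|\varepsilon^k-1|=|k\log_p\varepsilon|\gg\exp(-\sqrt X)$, a contradiction. So no pair is linked for large $X$.

\medskip

\noindent{\bf (2)} Let $\KK=\CC$ and $q_i=e^{2\pi{\rm i}\tau_i}$. Below, $c$ denotes constants independent of $X$. Write $z\approx z'$ if $|z-z'|\leq\exp(-X/c)$. Call an algebraic number {\em small} if its degree is at most $c$ and its logarithmic height is at most $c\sqrt X$. If $F\neq0$ is a polynomial over $\ZZ$ of bounded degree and height $O(\sqrt X)$, then $F(z)\approx0$ implies that $z\approx z'$ for a small root $z'$ of $F$.

Suppose that $q_i,q_j$ are linked. The modular invariant has ramification at most $3$, so $A_i,A_j$ have period ratios within $O(\exp(-X/3))$ of $\tau_i,\tau_j$. These stay in a compact subset of the upper half-plane. It follows that $\tau_j\approx\gamma(\tau_i)$ for an integer matrix $\gamma$ with positive determinant and small entries. If all the $\tau_i$ are algebraic, Liouville's inequality gives $\tau_j=\gamma(\tau_i)$ for large $X$, contrary to admissibility. The lemma holds in that case.

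Otherwise write $\tau_i=x_i\tau_1+y_i$ with $x_i,y_i$ real. If one of the $x_i,y_i$ is transcendental, call it $\zeta$. If not, put $\zeta=\tau_1$, which is then transcendental. We claim that if 1 or 2 fails for a large $X$, then one of the following holds:
\begin{itemize}
\item[(a)] each $\tau_i$ is $\approx$ a small algebraic number;
\item[(b)] each $x_i$ and each $y_i$ is $\approx$ a small rational number.
\end{itemize}
Note that every $\tau_k$ is an affine combination, with fixed rational coefficients, of any $r$ of the $\tau_i$.

Suppose that 1 fails. Then $\tau_k\approx\gamma_k(\tau_i)$ for $2r$ indices $k$, including $k=i$ with $\gamma_i=1$. If all the $\gamma_k$ fix $\infty$, we get (b). If not, the $\gamma_k$ have at least two different poles in $\PP^1(\QQ)$, and one of these occurs at most $r$ times. Choose $r+1$ of the indices, exactly one of which has this pole. The corresponding $\tau_k$ satisfy a fixed relation $\sum n_k\tau_k=n_0$ over $\ZZ$, with every $n_k$ in the sum non-zero. The rational function $\sum n_k\gamma_k(z)-n_0$ has a pole, so its numerator is non-zero. This numerator is $\approx0$ at $\tau_i$. Hence $\tau_i$, and with it every $\tau_k$, satisfies (a).

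Suppose that 2 fails, so that two different pairs are linked. If one of the two matrices fixes $\infty$, we get (b). Otherwise each link reads
\[(\gamma_{21}\tau_i+\gamma_{22})\tau_j-(\gamma_{11}\tau_i+\gamma_{12})\approx0,\qquad\gamma_{21}\det\gamma\neq0.\]
In the coordinates $\tau_1,\tau_2$, the left side is an irreducible quadratic polynomial. Its quadratic part determines the pair $\{i,j\}$, because the linear parts of the $\tau_k$ are pairwise non-proportional. So the two polynomials are coprime. Their resultants with respect to $\tau_2$ and to $\tau_1$ are non-zero and $\approx0$, which gives (a). The claim is proved.

If the $x_i,y_i$ are all algebraic, (b) is impossible for large $X$. Indeed Liouville's inequality would make them rational, and $q_1,q_2$ would be multiplicatively dependent. So in every case $\zeta\approx\zeta_X$ for some small algebraic $\zeta_X$. If this happened for all large $X$, Liouville's inequality would give $\zeta_X=\zeta_{X+1}$ from some point on, and $\zeta$ would be algebraic. This proves the lemma.

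\section{Proof of theorems \ref{th:two} and \ref{th:rank}.}\label{s:end}

\subsection{A criterion for algebraic independence.}

Lemma \ref{l:link} gives information only for infinitely many $X$. We therefore use Philippon's criterion (\cite{Ph1}, and \cite{NP}, chapter 8) in the following form, and we include its usual derivation.

\begin{Lemma}\label{l:crit}
Let $\xi\in\KK^{3n}$ and $\kappa>1$. Suppose that the following holds for infinitely many integers $X$. For every $V\in[4X,X^\kappa]$ and every $\xi'\in\KK^{3n}$ within $\exp(-V)$ of $\xi$, there is a polynomial $F$ over $\ZZ$, of degree and height at most $X$, with
\[|F(\xi)|\leq\exp(-V/2),\qquad F(\xi')\neq0.\]
Then $\trdeg\QQ(\xi)\geq\kappa-1$.
\end{Lemma}
\pf View $\xi$ as the projective point $(1:\xi:0)$. For an unmixed homogeneous ideal $I$ over $\QQ$, let $|I(\xi)|$ be its absolute value at $\xi$, and put ${\sf t}(I)=\deg I+h(I)$. For a form $F$, let $\|F\|_\xi$ be its normalized value at $\xi$. These quantities are defined in \cite{NP}, chapter 3, \S4. Let ${\mathfrak p}$ be a homogeneous prime of dimension $\geq0$, and let $\rho$ be the distance from $\xi$ to its zero set. Propositions 4.7, 4.13 and 4.11 of that chapter give the following.
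\begin{itemize}
\item[(i)] If $I$ has associated primes ${\mathfrak p}_j$ with exponents $k_j$, then $\sum k_j{\sf t}({\mathfrak p}_j)\ll{\sf t}(I)$ and $\sum k_j\log|{\mathfrak p}_j(\xi)|\leq\log|I(\xi)|+O({\sf t}(I))$.
\item[(ii)] $\deg{\mathfrak p}\cdot\log\rho\leq(1+\dim{\mathfrak p})^{-1}\log|{\mathfrak p}(\xi)|+O({\sf t}({\mathfrak p}))$.
\item[(iii)] Let $F\notin{\mathfrak p}$ have degree and height $O(X)$. Put $\Delta=\|F\|_\xi$ if $\rho<\|F\|_\xi$, and $\Delta=|{\mathfrak p}(\xi)|$ otherwise. There is an unmixed $I$ of dimension $\dim{\mathfrak p}-1$ with ${\sf t}(I)\ll X{\sf t}({\mathfrak p})$ and $\log|I(\xi)|\leq\log\Delta+O(X{\sf t}({\mathfrak p}))$. If $\dim{\mathfrak p}=0$, the last inequality holds with $|I(\xi)|=1$.
\end{itemize}
Let $d=\trdeg\QQ(\xi)$, suppose $d+1<\kappa$, and take a large $X$ as in the statement. For $i=0,\ldots,d$ we construct a prime ${\mathfrak p}_i$ of dimension $d-i$ with
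\[{\sf t}({\mathfrak p}_i)\ll X^i,\qquad-\log|{\mathfrak p}_i(\xi)|\gg X^{\kappa-i}{\sf t}({\mathfrak p}_i).\]
For ${\mathfrak p}_0$ take the ideal of forms vanishing at $\xi$.

Given ${\mathfrak p}_i$, property (ii) gives $-\log\rho\geq8X$, since $\kappa-i>1$. Put $V=\min(X^\kappa,-\frac12\log\rho)$. Then ${\mathfrak p}_i$ has a zero whose affine coordinates $\xi'$ are within $\exp(-V)$ of $\xi$. The corresponding $F$, made homogeneous, is not in ${\mathfrak p}_i$. It satisfies
\[\|F^8\|_\xi\leq\exp(8X-4V)\leq\max(\rho,\exp(-2X^\kappa)).\]
Apply (iii) to $F^8$. We have $\Delta\leq\max(|{\mathfrak p}_i(\xi)|,\exp(-2X^\kappa))$, and so
\[-\log|I(\xi)|\gg X^{\kappa-i}{\sf t}({\mathfrak p}_i).\]
For $i<d$, the right side is $\gg X^{\kappa-i-1}{\sf t}(I)$, and (i) provides ${\mathfrak p}_{i+1}$. For $i=d$ the left side is $0$, a contradiction.

\subsection{A lower bound for the transcendence degree.}

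\begin{Proposition}\label{p:main}
Keep the notation of sections \ref{s:theta} and \ref{s:zero}. Suppose that $m\geq2$, that $W$ is general, and that for infinitely many $X$ at most one pair of the $q_i$ is $X$-linked. Let $\lambda,\delta\in[0,1]$ satisfy
\begin{equation}\label{eq:cond}
\lambda k+\delta\,{\sf u}(k)\leq{\sf w}(k)\qquad(1\leq k\leq n).
\end{equation}
If $\delta>0$, suppose that $U$ is general and put $\xi=\omega$. If $\delta=0$, put $\xi=\omega^0$. Then
\[\trdeg\QQ(\xi)\geq\frac{2g}{t}(\lambda+\delta)-\lambda-1.\]
\end{Proposition}
\pf Suppose that $d=\trdeg\QQ(\xi)$ is smaller than this. Multiplying $\lambda$ and $\delta$ by a number slightly less than $1$, we may assume that the inequalities (\ref{eq:cond}) are strict. Choose $\kappa,\kappa'$ with
\begin{equation}\label{eq:kappa}
d+1<\kappa<\kappa'<\frac{2g}{t}(\lambda+\delta)-\lambda.
\end{equation}
We verify the hypothesis of lemma \ref{l:crit}, which will be a contradiction. Take a large $X$ with at most one linked pair. Take $V\in[4X,X^\kappa]$, and $\xi'$ within $\exp(-V)$ of $\xi$. Put
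\[S=\lceil V^{1/\kappa'}\rceil,\qquad\ell=\lfloor S^\lambda\rfloor,\qquad D=\lfloor S^\delta\rfloor-1.\]
Then $S(\log S)^2\leq X\leq V$, and $S$ tends to infinity with $X$.

The rows of $M(\xi')$ are linearly independent. Otherwise proposition \ref{p:zero} gives $B$ with $S^{w_B}\deg B\ll S^{\lambda k+\delta u_B}$. Then $(\deg B)^2\ll S^{4n}$, which is less than $\exp(\sqrt X)$, so lemma \ref{l:sub} applies. It gives $S^{{\sf w}(k)}\ll S^{\lambda k+\delta{\sf u}(k)}$, which is false for large $S$.

Let $J$ be given by proposition \ref{p:rank}. We have
\[|J|\ll S^{\lambda e+(\lambda+\kappa')t/2},\qquad N\gg S^{\lambda n+\delta g}.\]
By (\ref{eq:kappa}) the first exponent is the smaller, so $|J|\leq N/2$. We look for polynomials $b_\mu$ over $\ZZ$ in the $P_i,Q_i,R_i$, of degree at most $9nS$, such that
\begin{equation}\label{eq:siegel}
\sum_\mu b_\mu M_{\mu\gamma}=0\qquad(\gamma\in J).
\end{equation}
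The ratio of the number of linear equations to the number of unknown coefficients is at most $\frac12(1+\frac1{9n})^{3n}<\frac34$. By lemma \ref{l:height} and Siegel's lemma, there is a non-zero solution of height $O(S\log S)$.

The $b_\mu$ may all vanish at $\xi'$. We deal with this by a device of Chudnovsky (see \cite{Ch,Di}). Let $\nabla$ be a divided partial derivative in the $3n$ variables, of least possible order, such that the $\nabla b_\mu(\xi')$ are not all zero. Put
\[F_\beta=\sum_\mu(\nabla b_\mu)M_{\mu\beta}.\]
These polynomials have integer coefficients, and their degree and height are $O(S\log S)$, hence at most $X$. Since the rows of $M(\xi')$ are independent, $F_\beta(\xi')\neq0$ for some $\beta$.

Apply $\nabla$ to (\ref{eq:siegel}). By minimality, $F_\gamma(\xi')=0$ for $\gamma\in J$. Hence $|F_\gamma(\xi)|\leq\exp(-V+O(S\log S))$ for $\gamma\in J$. Proposition \ref{p:rank} extends this bound to every $\beta$. So $|F_\beta(\xi)|\leq\exp(-V/2)$, as required.

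\subsection{Conclusion of the proofs.}

\noindent{\bf Proof of theorem \ref{th:two}.} The $a_i$ define $n$ distinct points of $\PP^1(\QQ)$. So for $s<n$ the space $C_s$ is general, of dimension $s+1$. Given $m$ with $2\leq m\leq n$, take $s=m-2$. Then $U$ and $W$ are general, and
\[e=m-1,\qquad t=1,\qquad g=n-m+1.\]
Lemma \ref{l:link} provides the hypothesis on linked pairs. We apply proposition \ref{p:main} three times.

If $n=2m-1$, take $\lambda=0$ and $\delta=1$. We have ${\sf u}(k)\leq1\leq{\sf w}(k)$ for $k\leq m$, and ${\sf u}(k)\leq g=m={\sf w}(k)$ for $k>m$. So $\trdeg\QQ(\omega)\geq2m-1=n$.

If $n=2m-2$, so that $m\geq3$, take $\lambda=1/n$ and $\delta=1$. Here ${\sf u}(k)=0$ for $k<m-1$. For $k=m-1$ and $k=m$ we have ${\sf u}(k)=1$ and ${\sf w}(k)=m-1\geq2$. For $k>m$ we have ${\sf u}(k)\leq g=m-1$ and ${\sf w}(k)=m$. Thus ${\sf u}(k)+1\leq{\sf w}(k)$ for all $k$, which gives (\ref{eq:cond}). So $\trdeg\QQ(\omega)\geq n-1/n$. The left side is an integer, and (\ref{eq:main1}) follows.

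If $n=2m$, take $\lambda=1/2$ and $\delta=0$. Since $m\geq2$, we have ${\sf w}(k)\geq k/2$ for all $k$. So $\trdeg\QQ(\omega^0)\geq m-1/2$, which is (\ref{eq:main2}) for even $n$. For odd $n\geq5$, omit one point. For $n=3$, (\ref{eq:main2}) follows from theorem \ref{th:nest}.

\medskip

\noindent{\bf Proof of theorem \ref{th:rank}.} The elements of ${\cal Q}$ define distinct rational points of a projective space. Replace ${\cal Q}$ by an infinite subset whose Zariski closure $Z$ over $\QQ$ is irreducible. Let $r\geq2$ be the rank of the group that this subset generates, so that $Z$ spans $\PP^{r-1}$. Let ${\cal H}$ be the Hilbert function of $Z$. For large $s$ put $e={\cal H}(s)$, $m={\cal H}(s+1)$ and $t=m-e$. Since $\dim Z\geq1$, we have $t\geq1$, and $m/t$ tends to infinity with $s$.

Fix $s$. We choose $4rm$ points of ${\cal Q}$, one at a time, so that any $r$ of them impose independent conditions on linear forms and any $m$ of them impose independent conditions on forms of degree $s+1$. This is possible because each new point only has to avoid finitely many proper closed subsets of $Z$.

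By part 1 of lemma \ref{l:link}, for infinitely many $X$ we can select $n=2m$ of these points with no pair $X$-linked. The same selection occurs for infinitely many $X$; fix it. For these $n$ points, $C_{s+1}$ is general of dimension $m$. Also $\dim C_s=e$: if a form of degree $s$ vanishes at the points, its products with all linear forms vanish on $Z$, and so does the form itself.

Proposition \ref{p:main}, with $\lambda=1/2$, $\delta=0$ and $g=m+t$, gives $\trdeg\QQ(\omega^0)\geq m/t-1/2$. Now let $s$ tend to infinity.

\medskip

\noindent{\bf Proof of corollary \ref{cor}.} Take the numbers $q=2^{-i}3^{-j}$ with $i,j\geq1$ coprime and $q^{-2}\leq M$. There are $n\gg(\log M)^2$ of them. They form an admissible set which generates a group of rank $2$, and so do their squares.

Put $\theta(q)=\sum_{k\in\ZZ}q^{k^2}$, $x=\theta(q)^4$ and $y=\theta(-q)^4=(2\theta(q^2)^2-\theta(q)^2)^2$. Jacobi's formulas give
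\[E_4(q^2)=x^2-xy+y^2,\qquad2E_6(q^2)=(x+y)(2x-y)(2y-x).\]
By (\ref{eq:main2}), at least $\lfloor n/2\rfloor$ of the numbers $\theta(q),\theta(q^2)$ are algebraically independent. This is the first assertion.

For the second, put $\Delta(q)=q\prod_{k\geq1}(1-q^k)^{24}$ and $v=\Delta(q^2)/\Delta(q)$. Then
\[E_4(q)^3=\Delta(q)(1+256v)^3/v,\qquad E_6(q)^2=E_4(q)^3-1728\Delta(q),\]
and (\ref{eq:main2}) applies in the same way.

\end{document}
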